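\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\be}{{\bf e}}
\newcommand{\one}{{\bf 1}}
\newcommand{\sL}{{\mathsf L}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\sV}{{\mathsf V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}

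\begin{document}

\title[Failure of co-adapted coupling]{Failure of co-adapted coupling for Brownian motion and its iterated integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Kendall's conjecture that a Brownian motion can be coupled
co-adaptedly together with any finite set of its iterated integrals.
It fails in every dimension $n \ge 2$: on the free nilpotent group of
step $508$, two co-adapted Brownian motions started at different points
never meet. For $n \ge 10$ step three is enough, which is optimal, and
the two copies then keep a positive distance for all time.
By a nilpotent approximation that is uniform in the base point, we also
obtain compact equiregular sub-Riemannian manifolds on which no
co-adapted coupling meets.
\\ \\
Mathematics Subject Classification (2020):~ 60J60, 60H10, 58J65, 53C17.
\\
Keywords:~ co-adapted coupling, iterated integral, free nilpotent group,
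hypoelliptic diffusion, sub-Riemannian geometry.
\end{abstract}

\maketitle

\section{Introduction and main results}

In the paper \cite{ke}, where he coupled a multidimensional Brownian
motion together with all of its L\'evy areas, W. S. Kendall conjectured
that the areas can be replaced by any finite set of iterated path and
time integrals, as long as the two sets of initial values are
algebraically compatible. The couplings in question are co-adapted,
which means that neither copy may look into the future of the other.
Brownian motion with its iterated integrals is the universal local model
for diffusions under H\"ormander's condition. The conjecture thus asks
whether reflection coupling has a counterpart for hypoelliptic
diffusions.

We show that the conjecture is false for Brownian motion of every
dimension $n \ge 2$, even when no time integrals are included.

We first fix the setting. Let $G^N(\R^n)$ be the free nilpotent group of
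step $N$ over $\R^n$, and let $d$ be its left-invariant
Carnot--Carath\'eodory distance. The iterated Stratonovich integrals of
order at most $N$ of an $n$-dimensional Brownian motion $W$ form a
process $S(W)$ with values in $G^N(\R^n)$; see Section 3.
A {\it co-adapted coupling} started at $x, y \in G^N(\R^n)$ is a pair
\begin{equation}\label{def.XY}
X_t = x\, S(W)_t, \qquad Y_t = y\, S(W')_t,
\end{equation}
where $W$ and $W'$ are Brownian motions starting at $0$ with respect to
one and the same filtration. It is {\it successful} if $X$ and $Y$ meet
in finite time almost surely. Any two points of the group are compatible
initial values: without the adaptedness requirement a successful
coupling always exists (Example \ref{ex.max}). So the conjecture
predicts a successful co-adapted coupling for all $n$, $N$, $x$ and $y$.

\begin{theorem}\label{tm.main}
Let $n \ge 2$ and $N \ge 508$. For every co-adapted coupling on
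$G^N(\R^n)$ started at two different points,
\[
{\mathbb P}(X_t = Y_t \mbox{ for some } t \ge 0) = 0.
\]
\end{theorem}

In higher dimensions the obstruction appears at the first step beyond
the L\'evy areas, and it takes a stronger form.

\begin{theorem}\label{tm.three}
Let $n \ge 10$ and $N \ge 3$. For every co-adapted coupling on
$G^N(\R^n)$ started at two different points,
\[
\inf_{t \ge 0} d(X_t, Y_t) > 0 \qquad \mbox{almost surely.}
\]
\end{theorem}

The obstruction is local and does not depend on a group structure.
For a sub-Riemannian manifold $(M, \cD, g)$, write $\cD_k(x)$ for the
span at $x$ of the brackets of at most $k$ sections of $\cD$. For a
smooth positive measure $\mu$, let
$\Delta = {\rm div}_\mu \nabla^{\cD}$ be the sub-Laplacian. A co-adapted
coupling on $M$ is a pair of solutions of the martingale problem for
$\Delta/2$ with respect to a common filtration.

\begin{theorem}\label{tm.mfd}
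Let $(M, \cD, g)$ be a compact sub-Riemannian manifold of rank
$n \ge 10$ and dimension $n + \binom{n}{2} + 2\binom{n}{3}$, with
$\cD_3 = TM$. Suppose that near every point $\cD$ has an orthonormal
frame $V_1, \ldots, V_n$ such that
\begin{equation}\label{cond.M}
[[V_i, V_j], V_j](x) \in \cD_2(x) \qquad \mbox{for all $i$, $j$ and $x$.}
\end{equation}
Then, for every $\mu$, every co-adapted coupling started at two
different points of $M$ meets with probability zero.
\end{theorem}

Such manifolds are equiregular, and they exist for every $n$
(Example \ref{ex.mfd}).

The earlier existence results all supported the conjecture.
Ben Arous, Cranston and Kendall \cite{bck} coupled planar Brownian motion
with its area, and linear Brownian motion with its time integral.
Kendall and Price \cite{kp} added any finite number of iterated time
integrals to the latter. Kendall \cite{ke} settled $G^2(\R^n)$ for all
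$n$. Banerjee and Kendall \cite{bk} gave a construction for planar
Brownian motion with the integrals $\int (W^1)^i (W^2)^j \circ dW^2$,
which see only the metabelian quotient of $G^N(\R^2)$.
The negative results that we know concern the quality of a coupling.
On the Heisenberg group, co-adapted couplings cannot in general reach the
optimal rate \cite{bgm}, and they cannot keep the distance bounded in
$L^2$ \cite{bj}. We know of no earlier example of a nilpotent group on
which successful co-adapted couplings fail to exist.

The condition $n \ge 2$ in Theorem \ref{tm.main} is optimal because
$G^N(\R) \cong \R$. The condition $N \ge 3$ in Theorem \ref{tm.three} is
optimal by \cite{ke}. The numbers $508$ and $10$ have not been optimized.
We do not determine the smallest step at which coupling fails for
$2 \le n \le 9$, and we do not treat linear Brownian motion with mixed
path and time integrals.

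Our passage from the group to a manifold is in the spirit of the method by which Inahama and Taniguchi
\cite{it}, following Takanobu \cite{tak}, expanded the heat trace of an
equiregular sub-Riemannian manifold. They express the diffusion,
uniformly in its starting point, through the logarithm of the lifted
Brownian motion on $G^N(\R^n)$, and they use the dilations to separate
the leading part from the rest. We use the dilations similarly for the relative
position of two diffusions. On the group, $X^{-1}Y$ solves a controlled
equation which is homogeneous under the dilations, and we construct a
homogeneous function of it whose logarithm is a local submartingale for
every control. On a manifold the same equation is the leading part,
uniformly along the diagonal.

Two facts drive the proof of Theorem \ref{tm.main}. First, a letter can
be added to a word in $n$ ways but removed in only one. This forces
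a weighted tensor norm of $X^{-1}Y - \one$ to grow, whatever the
coupling. The computation is a graded version of the log-convexity of
norms along group orbits, familiar from Kempf and Ness \cite{kn}.
Second, this growth stops at the level where the tensor algebra is
truncated, but one can truncate so that the last coordinates are
conformal martingales whenever $dW'$ is a rotation of $dW$. Such
martingales do not hit zero, just as planar Brownian motion does not.
The homogeneous functions that we use are of the type introduced by
Hebisch and Sikora \cite{hs}. The description of a coupling by a
matrix-valued control is taken from \cite{ke}.

Section 2 collects facts from stochastic calculus. Section 3 derives the
equation for $X^{-1}Y$, and Section 4 contains the second derivative
formulas on which all estimates rest. Theorems \ref{tm.main},
\ref{tm.three} and \ref{tm.mfd} are proved in Sections 5, 6 and 7.
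Section 8 gives examples.

Co-adapted couplings are also called {\it immersion couplings}.
Markovian couplings are special cases, so our theorems apply to them.

\section{Preliminaries from stochastic calculus}

Let $W, W'$ be $n$-dimensional Brownian motions for a common filtration.
We use four standard facts; see \cite{ry} for the background.

\medskip

{\bf (a)}~The control: By the Kunita--Watanabe inequality,
$d\la W^i, W'^j \ra_t = (J_t)_{ji}\, dt$ for a progressively measurable
process $J_t$ of $n \times n$ matrices of operator norm at most one.
By the singular value decomposition, these matrices form the convex hull
of the orthogonal group $O(n)$.

\medskip

{\bf (b)}~It\^o's formula: Let $\sL_i, \sR_i, {\mathsf B}$ be smooth
vector fields with $[\sL_i, \sR_j] = 0$ for all $i,j$, and let
\[
dZ = \sum_i \sL_i(Z) \circ dW^i + \sum_i \sR_i(Z) \circ dW'^i
 + {\mathsf B}(Z)\, dt.
\]
For smooth $f$, the drift of $f(Z_t)$ is $\cL_{J_t} f(Z_t)\,dt$, where
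\[
\cL_J = \frac12 \sum_i (\sL_i^2 + \sR_i^2)
 + \sum_{i,j} J_{ji} \sL_i \sR_j + {\mathsf B}.
\]
This is affine in $J$. Hence a bound for $\cL_J f(z)$ by a constant holds
for every control once it holds for all $J \in O(n)$. For such $J$,
\begin{equation}\label{eq.sq}
\cL_J = \frac12 \sum_i \Bigl( \sL_i + \sum_j J_{ji} \sR_j \Bigr)^2
 + {\mathsf B}.
\end{equation}

\medskip

{\bf (c)}~Polarity of zero: Let $\varrho$ be a continuous non-negative
adapted process with $\varrho_0 > 0$, and let $\tau$ be its first zero.
If $\log \varrho_t + Ct$ is a local submartingale on $[0, \tau)$ for a
constant $C$, then $\tau = \infty$ almost surely. Indeed, on
$\{\tau < \infty\}$ the local martingale part would tend to $-\infty$ as
$t \nearrow \tau$. This is impossible, because that part is a
time-changed Brownian motion. The same holds for a process restarted at
a time $t_0$, on the event $\{\varrho_{t_0} > 0\}$.

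\medskip

{\bf (d)}~Tanaka's formula: For a continuous semimartingale $\xi$, the
process $\xi_t^+ - \int_0^t 1_{\{\xi_s > 0\}}\, d\xi_s$ is
non-decreasing.

\section{Free nilpotent Lie group and coupled Brownian motions}

We follow \cite[Chapter 7]{fv} and \cite[Section 3]{it}. Let
$T^N(\R^n) = \bigoplus_{k=0}^N (\R^n)^{\otimes k}$ be the truncated
tensor algebra, with unit $\one$. Let $\be_1, \ldots, \be_n$ be the
standard basis of $\R^n$, and write $|\cdot|$ for the standard norm of a
real or complex tensor. The Lie algebra generated by $\R^n$ is
$\fg^N(\R^n)$, and $G^N(\R^n) = \exp \fg^N(\R^n)$. The dilation
$\delta_\lambda$ multiplies the $k$th level by $\lambda^k$.
Every continuous function $f$ on $G^N(\R^n)$ with
$f \circ \delta_\lambda = \lambda f$ for $\lambda > 0$ satisfies
\begin{equation}\label{ineq.hom}
|f(x^{-1}y)| \le C_f\, d(x,y).
\end{equation}

The lift $S(W)$ solves $dS = \sum_i (S \otimes \be_i) \circ dW^i$ with
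$S_0 = \one$. For the pair \eqref{def.XY} put
\[
D_t = X_t^{-1} Y_t,
\]
and let $a_t = a_0 + W'_t - W_t$ be the first level of $D_t$. Then
\[
dD = -\sum_i (\be_i \otimes D) \circ dW^i
 + \sum_i (D \otimes \be_i) \circ dW'^i .
\]
Left and right multiplications commute, so Item {\bf (b)} applies with
${\mathsf B} = 0$. For $J \in O(n)$, formula \eqref{eq.sq} becomes
\begin{equation}\label{eq.LJ}
\cL_J f(D) = \frac12 \sum_{i=1}^n \frac{d^2}{dt^2} \Big|_{t=0} f(D^i(t)),
\qquad
D^i(t) = e^{-t \be_i}\, D\, e^{t J \be_i}.
\end{equation}
We have $\cL_J (f \circ \delta_\lambda) = \lambda^2 (\cL_J f) \circ
\delta_\lambda$. So, for a power or the logarithm of a homogeneous
function, the sign of $\cL_J f$ can be checked after a dilation. Set
\[
q_i = J\be_i - \be_i, \qquad
\theta = \sum_i |q_i|^2 = 2n - 2\,{\rm tr}\, J .
\]

The first lemma says that the two copies cannot meet unless the
underlying Brownian motions separate first.

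\begin{lemma}\label{lm.sep}
Let $x \ne y$ and $\zeta = \inf\{t \ge 0 \mid a_t \ne 0\}$. There is a
constant $c > 0$ such that, almost surely, $d(X_t, Y_t) \ge c$ for all
finite $t \le \zeta$.
\end{lemma}

\begin{proof}
The processes $W$ and $W'$ agree up to $\zeta$. Hence
$D_t = S(W)_t^{-1} D_0 S(W)_t$ for $t \le \zeta$. Conjugation does not
change the lowest non-zero level of $D_0 - \one$, say the $k$th.
Apply \eqref{ineq.hom} to the $k$th root of the norm of that level.
\end{proof}

The next lemma is the source of growth in the proof of
Theorem \ref{tm.main}.

\begin{lemma}\label{lm.fock}
Let $J \in O(n)$, put $C_i E = E \otimes J\be_i - \be_i \otimes E$, and
let $C_i^\dagger$ be the adjoint for the standard inner product. For
every $k \ge 1$ and $E \in (\C^n)^{\otimes k}$ there is
$\lambda \in [0,2]$ such that
\[
\sum_i |C_i E|^2 = 2(n - 1 + \lambda)|E|^2, \qquad
\sum_i |C_i^\dagger E|^2 = 2\lambda |E|^2 .
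\]
\end{lemma}

\begin{proof}
Write $L_i E = \be_i \otimes E$ and $R_i E = E \otimes J\be_i$. These
are isometries. On levels $k \ge 1$ we have
$\sum_i L_i L_i^\dagger = \sum_i R_i R_i^\dagger = {\rm Id}$ and
\[
\sum_i L_i^\dagger R_i = \sum_i R_i L_i^\dagger = U,
\]
where $U(x_1 \otimes \cdots \otimes x_k)
= x_2 \otimes \cdots \otimes x_k \otimes Jx_1$. The map $U$ is unitary.
Expanding the squares gives both formulas with
$\lambda |E|^2 = |E|^2 - {\rm Re}\la UE, E \ra$.
\end{proof}

\section{Gauges on graded Euclidean spaces}

Let $\cE = \bigoplus_{k \ge 1} \cE_k$ be a finite-dimensional real
Euclidean space with an orthogonal grading and norm $\|\cdot\|$. Let
$\cN$ be multiplication by $k$ on $\cE_k$. For $E \ne 0$, the
{\it gauge} $\rho(E) > 0$ is defined by
\[
\sum_k \rho(E)^{-2k} \|E_k\|^2 = 1,
\]
and $\rho(0) = 0$. The gauge is continuous, smooth away from $0$ and
homogeneous of degree one under the dilations. Moreover, $\rho(E) \le 1$
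if and only if $\|E\| \le 1$.

Throughout this section $E(t)$ is a smooth curve with $\|E(0)\| = 1$.
We write
\[
E = E(0), \quad v = E'(0), \quad w = E''(0), \quad
\bar k = \la E, \cN E \ra \ge 1,
\]
and $\sigma'$, $\sigma''$ denote the derivatives of
$\sigma(t) = \log \rho(E(t))$ at $t = 0$.

\begin{lemma}\label{lm.gauge}
We have $\sigma' = \la E, v \ra / \bar k$ and
\begin{equation}\label{eq.gauge}
\bar k \sigma'' = \|v\|^2 + \la E, w \ra
 - 4\sigma' \la \cN E, v \ra + 2 \sigma'^2 \|\cN E\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The curve $F(t) = e^{-\sigma(t) \cN} E(t)$ lies on the unit sphere. So
$\la F, F' \ra = 0$ and $\|F'\|^2 + \la F, F'' \ra = 0$. Insert
\[
F'(0) = v - \sigma' \cN E, \qquad
F''(0) = w - 2\sigma' \cN v + \sigma'^2 \cN^2 E - \sigma'' \cN E. \qedhere
\]
\end{proof}

\begin{lemma}\label{lm.raise}
Suppose that $E'(t) = AE(t) + q$, where $q \in \cE_1$ and $A$ is a linear
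map with $A\cE_k \subset \cE_{k+1}$. Then
\[
2 \bar k \sigma'' \ge \|q\|^2 - 8 \la E_1, q \ra^2
 + \sum_{k \ge 1} \|A E_k\|^2
 - \sum_{k \ge 2} \frac{k+7}{k-1} \|A^* E_k\|^2 .
\]
\end{lemma}

\begin{proof}
Put $y = v + A^* E$. Since $w = Av$,
\[
\|v\|^2 + \la E, w \ra
= \tfrac12 \|y\|^2 + \tfrac12 \|v\|^2 - \tfrac12 \|A^* E\|^2 .
\]
From $A \cN = (\cN - 1)A$ and $(\cN - 1) q = 0$ we get
$\la \cN E, A^* E \ra = \la E, (\cN - 1) v \ra$, that is,
$2 \la \cN E, v \ra = \la \cN E, y \ra + \la E, v \ra$.
Substituting both identities into \eqref{eq.gauge} gives
\[
2 \bar k \sigma'' = \|y - 2\sigma' \cN E\|^2 + \|v\|^2 - \|A^* E\|^2
 - \frac{4 \la E, v \ra^2}{\bar k}.
\]
We drop the first term. The levels are orthogonal, so
$\|v\|^2 = \|q\|^2 + \sum_k \|AE_k\|^2$ and
$\|A^*E\|^2 = \sum_{k \ge 2} \|A^* E_k\|^2$. Finally,
$\la E, v \ra = \la E_1, q \ra + \sum_{k \ge 2} \la A^* E_k, E_{k-1} \ra$,
and the Cauchy--Schwarz inequality yields
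\[
\la E, v \ra^2 \le 2 \la E_1, q \ra^2
 + 2 \bar k \sum_{k \ge 2} \frac{\|A^* E_k\|^2}{k-1}. \qedhere
\]
\end{proof}

A graded Hermitian space is regarded as a Euclidean space by taking the
real part of its inner product. The last lemma expresses that
$\log \rho$ is then plurisubharmonic.

\begin{lemma}\label{lm.psh}
Let $\cE$ be Hermitian. If two curves through a unit vector $E$ have
first derivatives $v$ and $\sqrt{-1}\, v$ and second derivatives $w$ and
$-w$, then $\sigma_1'' + \sigma_2'' \ge 0$.
\end{lemma}

\begin{proof}
Let $(\cdot,\cdot)$ be the Hermitian product, linear in the first
variable, and put $\beta = (v, E)/\bar k$. Then
$\sigma_1' = {\rm Re}\, \beta$ and $\sigma_2' = -{\rm Im}\, \beta$.
Adding the two instances of \eqref{eq.gauge}, we find
\[
\bar k (\sigma_1'' + \sigma_2'')
= 2\|v\|^2 - 4\, {\rm Re}\{ \bar\beta\, (v, \cN E) \}
 + 2 |\beta|^2 \|\cN E\|^2
= 2 \|v - \beta \cN E\|^2. \qedhere
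\]
\end{proof}

\section{Brownian motion on $\R^2$}

Until the proof of Theorem \ref{tm.main} at the end of this section, let
\[
n = 2, \qquad m = 500, \qquad N = m + 8 .
\]
We construct two gauges. Each of them will have a logarithm with
non-negative drift in the region where it is the larger of the two.

Take the orthonormal basis
$\be_z = (\be_1 - \sqrt{-1}\,\be_2)/\sqrt2$,
$\be_{\bar z} = (\be_1 + \sqrt{-1}\,\be_2)/\sqrt2$ of $\C^2$. The
$\be_z$-coordinate of $x \in \R^2$ is
$x_z = (x^1 + \sqrt{-1}\, x^2)/\sqrt2$. A tensor $D$ has coordinates
$D_I$ indexed by the words $I$ in the letters $z, \bar z$.

Let $\cW$ be the set of non-empty words of the form
\[
z^i I z^j, \qquad 0 \le i, j \le 4, \quad |I| \le m.
\]
It contains every non-empty word of length at most $m$, and its longest
words have length $N$. Deleting the first or the last letter of a word
in $\cW$ gives a word in $\cW$ or the empty word. Call a word in $\cW$
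{\it conformal} if it has length at least $m$, begins with $zz$ and ends
with $zz$.

Let $\cE$ be the space of complex tensors supported on $\cW$, graded by
length, and let $P$ be the coordinate projection onto $\cE$. For
$E \in \cE$, let $E^c$ be the part supported on conformal words.

\begin{lemma}\label{lm.obs}
For $m \le k \le N$ and $E \in \cE_k$,
\[
|E|^2 \le 11 \bigl( |P(E \otimes \be_z - \be_z \otimes E)|^2
 + |E^c|^2 \bigr).
\]
\end{lemma}

\begin{proof}
The word $z^k$ is conformal. Every other word of length $k$ can be
written in a unique way as $I_l = z^l K z^{s-l}$, where $K$ begins and
ends with $\bar z$, $s = k - |K|$ and $0 \le l \le s$. It suffices to
prove the inequality for each $K$ separately.

Put $x_l = E_{I_l}$ and $x_{-1} = x_{s+1} = 0$. For $0 \le l \le s+1$
let $y_l$ be the coordinate of $P(E \otimes \be_z - \be_z \otimes E)$ at
the word $I'_l = z^l K z^{s+1-l}$. Then
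\[
y_l = x_l - x_{l-1} \qquad \mbox{whenever } I'_l \in \cW.
\]
We may assume $|K| \le m$, since otherwise all $x_l$ vanish.

If $s \le 3$, every $I'_l$ belongs to $\cW$. Hence
$x_l = y_0 + \cdots + y_l$ and
$\sum |x_l|^2 \le 10 \sum |y_l|^2$.

Let $s \ge 4$. Then $x_2, \ldots, x_{s-2}$ are coordinates of $E^c$.
Let $l \in \{1, 2\}$. If $I_{l-1} \notin \cW$, then $x_{l-1} = 0$.
If $I_{l-1} = z^i I z^j \in \cW$ as in the definition, then $i \le 1$,
so that $I'_l = z I_{l-1} \in \cW$. In both cases
$|x_{l-1}| \le |x_l| + |y_l|$. Therefore
\[
|x_0|^2 + |x_1|^2 \le 5 (|y_1|^2 + |y_2|^2 + |x_2|^2).
\]
In the same way,
$|x_s|^2 + |x_{s-1}|^2 \le 5(|y_s|^2 + |y_{s-1}|^2 + |x_{s-2}|^2)$.
Adding these two inequalities and $\sum_{l=2}^{s-2} |x_l|^2$ gives the
claim.
\end{proof}

Next we choose weights. Put $r_1 = 1$, $r_2 = 17$ and
\[
r_{k+1} = \frac34 \cdot \frac{k+7}{k-1}\, r_k \quad (2 \le k < m),
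\qquad
r_{k+1} = 132\, r_k \quad (m \le k \le N).
\]
Set $\gamma_k = r_1 \cdots r_k$, $\eta = 132^{-9}$ and
$r^* = r_{N+1} = r_m/\eta$. We have
\[
r_m = 17 \Bigl(\frac34\Bigr)^{498} \binom{506}{8} < 2 \cdot 10^{-44},
\qquad 132^{18} < 2 \cdot 10^{38},
\]
and consequently
\begin{equation}\label{def.ve}
\ve := 2\sqrt{r^*/\eta} < 1/100 .
\end{equation}
The ratio $r_{k+1}/r_k$ decreases for $2 \le k < m$. Hence
$r_k \ge \min(r_2, r_m) = r_m$ for all $k \ge 2$. Also $r_k \le r^*$ for
$k \ge m-1$.

For $E \in \cE$ define
\[
\|E\|^2 = \sum_{k=1}^N \gamma_k |E_k|^2,
\qquad
\|E\|_*^2 = |E_z|^2 + \frac1\eta \sum_{k=m}^N \gamma_k |E_k^c|^2 .
\]
The second expression is a norm on the graded space spanned by the word
$z$ and the conformal words. Let $\rho$ and $\rho_*$ be the gauges of
these two norms. We view them as functions of $D \in G^N(\R^2)$ through
$E = PD$. Both vanish at $\one$. If $a$ is the first level of $D$, then
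$\rho(D) \ge |a|$ and $|E_z|^2 = |a|^2/2$.

\begin{proposition}\label{pr.low}
If $\rho(D) > 0$ and $\rho_*(D) \le \rho(D)$, then
$\cL_J \log \rho\,(D) \ge 0$ for all $J \in O(2)$.
\end{proposition}

\begin{proof}
We may assume $\rho(D) = 1$. Put $p_k = \gamma_k |E_k|^2$ and
$p_k^c = \gamma_k |E_k^c|^2$. Then $\sum_k p_k = 1$, and
$\|E\|_* \le 1$ gives $\sum_{k \ge m} p_k^c \le \eta$.

Since $\cW$ is stable under deletion of end letters, the curve
$PD^i(t)$ solves $E' = A_i E + q_i$ with $A_i = PC_i$. For the same
reason, the adjoint of $A_i$ for $\|\cdot\|$ equals $r_k C_i^\dagger$ on
$\cE_k$ for $k \ge 2$. We apply Lemma \ref{lm.raise} for $i = 1,2$ and
use $\sum_i \la a, q_i \ra^2 \le 4 p_1$. By \eqref{eq.LJ},
\begin{equation}\label{ineq.sumB}
4 \bar k\, \cL_J \log \rho\,(D) \ge \theta + \sum_{k=1}^N B_k,
\end{equation}
where $B_1 = r_2 \sum_i |C_i a|^2 - 32 p_1$ and
\[
B_k = \gamma_k \sum_i \Bigl( r_{k+1} |P C_i E_k|^2
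 - \frac{k+7}{k-1}\, r_k |C_i^\dagger E_k|^2 \Bigr)
\qquad (k \ge 2).
\]

Lemma \ref{lm.fock} gives $B_1 \ge (34 - 32) p_1 = 2p_1$. For
$2 \le k < m$ the projection $P$ has no effect, and the same lemma gives
\[
B_k = 2 r_{k+1} p_k \Bigl( 1 + \lambda - \frac43 \lambda \Bigr)
 \ge \frac23 r_m p_k .
\]

Now let $m \le k \le N$. We have
$C_i E_k = [E_k, \be_i] + E_k \otimes q_i$. The inequality
$|x+y|^2 \ge \frac12 |x|^2 - |y|^2$ and the unitary change from
$\be_1, \be_2$ to $\be_z, \be_{\bar z}$ give
\[
\sum_i |PC_i E_k|^2
\ge \frac12 \sum_i |P[E_k, \be_i]|^2 - \theta |E_k|^2
\ge \frac12 |P[E_k, \be_z]|^2 - \theta |E_k|^2 .
\]
We use Lemma \ref{lm.obs} here, and Lemma \ref{lm.fock} for the negative
term of $B_k$. Since $4(k+7)/(k-1) \le 5$,
\[
B_k \ge r_{k+1} \Bigl( \frac{p_k}{22} - \frac{p_k^c}{2} - \theta p_k \Bigr)
 - 5 r_k p_k
\ge r_m p_k - r^* \Bigl( \frac{p_k^c}{2} + \theta p_k \Bigr).
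\]

Summing over $k$, the right-hand side of \eqref{ineq.sumB} is at least
\[
(1 - r^*)\theta + \frac23 r_m - \frac12 r^* \eta \ge \frac16 r_m > 0.
\qedhere
\]
\end{proof}

\begin{proposition}\label{pr.top}
If $\rho_*(D) \ge \rho(D) > 0$, then $\cL_J \log \rho_*\,(D) \ge 0$ for
all $J \in O(2)$.
\end{proposition}

\begin{proof}
We may assume $\rho_*(D) = 1$, so that $\|E\|_* = 1$ and $\|E\| \le 1$.
We apply Section 4 to the norm $\|\cdot\|_*$. Let $v_i$ and $w_i$ be the
first and second derivatives of $D^i(t)$ at $t=0$, restricted to the word
$z$ and the conformal words. Before the restriction they are
\[
D \otimes y - x \otimes D \quad \mbox{and} \quad
D \otimes y \otimes y - 2\, x \otimes D \otimes y + x \otimes x \otimes D,
\]
where $x = \be_i$ and $y = J\be_i$.

Suppose first that $J$ is a rotation. Then $y_z = \omega x_z$ for a
complex number $\omega$ which does not depend on $i$. A conformal word
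has the letters $zz$ at both ends. Hence $v_i = x_z v$ and
$w_i = x_z^2 w$, where $v$ and $w$ do not depend on $i$. This is also
true at the word $z$, where the two derivatives are $(\omega - 1) x_z$
and $0$. Since $(\be_2)_z = \sqrt{-1}\, (\be_1)_z$, Lemma \ref{lm.psh}
gives the claim.

Suppose next that $J$ is a reflection. Then ${\rm tr}\, J = 0$ and
$\theta = 4$, so
\[
\sum_i \|v_i\|_*^2 \ge \sum_i |(q_i)_z|^2 = 2 .
\]
We show that the other terms of \eqref{eq.gauge} are small. The standard
operator norm of $C_i$ is at most $2$, and $\|E\| \le 1$. By
\eqref{def.ve},
\[
\|v_i^c\|_*^2 \le \frac4\eta \sum_{k \ge m} \gamma_k |E_{k-1}|^2
 \le \frac{4r^*}{\eta} = \ve^2,
\qquad
\|w_i\|_*^2 \le \frac{16}{\eta} \sum_{k \ge m} \gamma_k |E_{k-2}|^2
 \le \ve^4 .
\]
Moreover $|E_z|^2 = |a|^2/2 \le 1/2$. So at least half of $\|E\|_*^2$ lies
on levels $k \ge m$, and $\bar k \ge 250$. Since
$|E_z|\,|(q_i)_z| \le 1$,
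\[
|\la E, v_i \ra_*| \le 1 + \ve, \qquad
|\la \cN E, v_i \ra_*| \le 1 + N\ve .
\]
Therefore \eqref{eq.gauge} gives
\[
2 \bar k\, \cL_J \log \rho_*\,(D)
\ge 2 - 2\ve^2 - \frac{8 (1+\ve)(1 + 508\ve)}{250} > 1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.main}]
First let $n = 2$ and $N = 508$. The function
$\varrho = \max(\rho, \rho_*)$ has the same zeros as $\rho$. Choose a
smooth function $\psi$ on $[0, \infty)$ which is constant near $0$,
negative on $[0,1)$ and equal to $\log$ on $[1/2, \infty)$. On
$\{\rho > 0\}$ the function $\psi(\rho_*/\rho)$ is smooth, and
\[
\log \varrho = \log \rho + \psi(\rho_*/\rho)^+ .
\]
By Item {\bf (d)}, as long as $\rho(D_t) > 0$, the finite variation part
of $\log \varrho(D_t)$ is the sum of a non-decreasing process and
\[
\int \bigl( 1_{\{\rho_* \le \rho\}}\, \cL_{J_t} \log \rho
 + 1_{\{\rho_* > \rho\}}\, \cL_{J_t} \log \rho_* \bigr)(D_t)\, dt .
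\]
The integrand is non-negative by Propositions \ref{pr.low} and
\ref{pr.top} and Item {\bf (b)}. Item {\bf (c)} now shows that, for
every $t_0 \ge 0$, almost surely
\begin{equation}\label{eq.never}
a_{t_0} \ne 0 \quad \Longrightarrow \quad
D_t \ne \one \ \mbox{ for all } t \ge t_0 .
\end{equation}

Now let $n \ge 2$ and $N \ge 508$. The projection of $\R^n$ onto a
coordinate plane induces a homomorphism
$G^N(\R^n) \to G^{508}(\R^2)$, which maps $(X, Y)$ to a co-adapted
coupling. A non-zero vector has a non-zero projection onto some
coordinate plane. So \eqref{eq.never} holds in this case as well, and
almost surely it holds for all rational $t_0$ at once.

Suppose that $D_t = \one$ for some $t$. Then $t > \zeta$ by
Lemma \ref{lm.sep}. Hence $a_{t_0} \ne 0$ for some rational $t_0 < t$,
which contradicts \eqref{eq.never}.
\end{proof}

\section{Iterated integrals of order three}

In this section $n \ge 10$. Let $\fm = \fm_1 \oplus \fm_2 \oplus \fm_3$
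be the quotient of $\fg^3(\R^n)$ by the span of the elements
$[[\be_i, \be_j], \be_j]$. We realize $\fm$ inside the tensor algebra by
discarding, on the third level, all words with a repeated letter. We
give it the standard tensor norm. Its layers have dimensions $n$,
$\binom n2$ and $2\binom n3$. Elements of $\fm_2$ are antisymmetric
matrices. All brackets in this section are taken in $\fm$.

\begin{lemma}\label{lm.br}
Let $a, x \in \R^n$, $b \in \fm_2$, and let $S$ be a symmetric matrix
with Hilbert--Schmidt norm $|S|$. Then
\begin{enumerate}
\item $|[a,x]|^2 \le 2|a|^2|x|^2$ and
 $\sum_j |[a, \be_j]|^2 = 2(n-1)|a|^2$;
\item $|[b,x]|^2 \le 3|b|^2|x|^2$ and
 $\sum_j |[b, \be_j]|^2 = 2(n-2)|b|^2$;
\item $\bigl| \sum_{j,l} S_{jl} [[a, \be_j], \be_l] \bigr|^2
 \le 6|a|^2|S|^2$ and $|[a,[a,x]]|^2 \le 6|a|^4|x|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Discarding words decreases the norm, so the upper bounds may be checked
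in the tensor algebra. There
$|[a,x]|^2 = 2|a|^2|x|^2 - 2\la a, x\ra^2$, which gives (1).

Next, $|b \otimes x - x \otimes b|^2 = 2|b|^2|x|^2 + 2|bx|^2$. The
singular values of $b$ come in pairs, so $|bx|^2 \le |b|^2|x|^2/2$.
In $\fm$ we have
$[b, \be_j] = b^{(j)} \otimes \be_j - \be_j \otimes b^{(j)}$, where
$b^{(j)}$ is $b$ with its $j$th row and column set to zero. Its squared
norm is $2|b^{(j)}|^2$, and $\sum_j |b^{(j)}|^2 = (n-2)|b|^2$.
This proves (2).

The tensor in (3) has entries $a_i S_{jl} - 2a_j S_{il} + a_l S_{ij}$,
and its squared norm is $6|a|^2|S|^2 - 6|Sa|^2$. The last bound is a
special case, because $[a,[a,x]] = [[x,a],a]$.
\end{proof}

For $N \ge 3$ and $D \in G^N(\R^n)$, let $u = a + b + c$ be the image of
$\log D$ in $\fm$, split into its three layers. Let $\rho$ be the gauge
of $\fm$, and write $\rho(D) = \rho(u)$. By the
Baker--Campbell--Hausdorff formula, the vector fields of Section 3
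project to
\begin{equation}\label{eq.LR}
\begin{aligned}
\sL_i(u) &= -\be_i + \tfrac12 [u, \be_i] - \tfrac1{12} [u, [u, \be_i]], \\
\sR_i(u) &= \be_i + \tfrac12 [u, \be_i] + \tfrac1{12} [u, [u, \be_i]].
\end{aligned}
\end{equation}
Fix $J \in O(n)$ and put $h_i = (\be_i + J\be_i)/2$. The image of
$\log D^i(t)$ is an integral curve of
$\sV_i = \sL_i + \sum_j J_{ji} \sR_j$. Its first and second derivatives
at $t=0$ are
\begin{align}
v_i = \sV_i(u) &= q_i + [a, h_i]
 + \bigl( [b, h_i] + \tfrac1{12} [a, [a, q_i]] \bigr), \label{eq.vi} \\
w_i &= [q_i, h_i]
 + \bigl( [[a, h_i], h_i] - \tfrac1{12} [[a, q_i], q_i] \bigr).
 \label{eq.wi}
\end{align}

\begin{proposition}\label{pr.three}
Let $\rho(u) = 1$ and put $p_1 = |a|^2$, $p_2 = |b|^2$. Then
\[
\cL_J \log \rho\,(u) \ge \frac{\theta}{48} + \frac{3n - 29}{12}(p_1 + p_2),
\qquad
\sum_i \bigl(\sV_i \log \rho\,(u)\bigr)^2 \le 13 (p_1 + p_2).
\]
\end{proposition}

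\begin{proof}
Put $p_3 = |c|^2$, so that $p_1 + p_2 + p_3 = 1$. The matrix
$\Sigma = \sum_i q_i \otimes q_i$ satisfies
\begin{equation}\label{eq.Sigma}
0 \le \Sigma \le 4\,{\rm Id}, \qquad {\rm tr}\, \Sigma = \theta, \qquad
\sum_i h_i \otimes h_i = {\rm Id} - \Sigma/4 .
\end{equation}
We sum \eqref{eq.gauge} over $i$ and estimate the terms in turn.

We begin with $\sum_i |v_i|^2$. By \eqref{eq.Sigma} and Lemma \ref{lm.br},
\[
\sum_i |[a, h_i]|^2 \ge 2(n-1)p_1 - \tfrac12 p_1 \theta, \qquad
\sum_i |[b, h_i]|^2 \ge 2(n-2)p_2 - \tfrac34 p_2 \theta,
\]
and $\sum_i |\frac1{12}[a,[a,q_i]]|^2 \le p_1\theta/24$. Using
$|x+y|^2 \ge \frac34|x|^2 - 3|y|^2$ on the third layer, we get
\begin{equation}\label{ineq.1}
\sum_i |v_i|^2 \ge \theta \bigl( 1 - \tfrac58 p_1 - \tfrac9{16} p_2 \bigr)
 + 2(n-1) p_1 + \tfrac32 (n-2) p_2 .
\end{equation}

Next we treat $\sum_i \la u, w_i \ra$. Since
$\la b, [q_i, h_i] \ra = 2 \la q_i, b h_i \ra$ and
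$\sum_i |bh_i|^2 \le p_2$,
\[
\Bigl| \sum_i \la b, [q_i, h_i] \ra \Bigr|
\le 2\sqrt{\theta p_2} \le \tfrac14 \theta + 4 p_2 .
\]
In $\fm$ we have $\sum_j [[a, \be_j], \be_j] = 0$. By \eqref{eq.wi} and
\eqref{eq.Sigma}, the third layer of $\sum_i w_i$ is therefore
$-\frac13 \sum_{j,l} \Sigma_{jl} [[a, \be_j], \be_l]$. We have
$|\Sigma|^2 \le 4\theta$, so by Lemma \ref{lm.br} (3) its inner product
with $c$ is at most
$(\frac83 p_1 p_3 \theta)^{1/2} \le \frac12 p_3 \theta + \frac43 p_1$ in
absolute value. Thus
\begin{equation}\label{ineq.2}
\sum_i \la u, w_i \ra \ge
 -\theta \bigl( \tfrac14 + \tfrac12 p_3 \bigr) - \tfrac43 p_1 - 4 p_2 .
\end{equation}

The last two terms of \eqref{eq.gauge} add up to at least
$-2 \la \cN u, v_i \ra^2 / |\cN u|^2$. Let $x \in \R^n$ be a unit
vector. The vector $v = \sum_i x^i v_i$ is given by \eqref{eq.vi} with
$q = Jx - x$ and $h = (x + Jx)/2$, and $|h|^2 + |q|^2/4 = 1$. By
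Lemma \ref{lm.br}, its three layers satisfy
\[
\la a, v^{(1)} \ra^2 \le 4p_1, \qquad
|v^{(2)}|^2 \le 2p_1, \qquad
|v^{(3)}|^2 \le 3p_2 + \tfrac16 p_1 .
\]
Put $Q = \frac{37}6 p_1 + 3p_2$. The Cauchy--Schwarz inequality and a
supremum over $x$ give
\begin{equation}\label{ineq.rad}
\sum_i \la \cN u, v_i \ra^2 \le (1 + 4p_2 + 9p_3) Q, \qquad
\sum_i \la u, v_i \ra^2 \le (1 + p_2 + p_3) Q .
\end{equation}
The second bound and Lemma \ref{lm.gauge} prove the second assertion.
Moreover,
\[
1 + 4p_2 + 9p_3 = p_1 + 5p_2 + 10p_3 \le \tfrac54 |\cN u|^2 .
\]
So the last two terms of \eqref{eq.gauge}, summed over $i$, are at least
$-\frac52 Q$. Adding \eqref{ineq.1} and \eqref{ineq.2}, we obtain
\[
2 \bar k\, \cL_J \log \rho\,(u) \ge
\theta \bigl( \tfrac34 - \tfrac58 p_1 - \tfrac9{16} p_2 - \tfrac12 p_3 \bigr)
+ \bigl( 2n - \tfrac{75}4 \bigr) p_1 + \tfrac{3n - 29}{2}\, p_2 .
\]
The coefficient of $\theta$ is at least $1/8$. For $n \ge 10$ the
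coefficient of $p_1$ is at least that of $p_2$, which is positive.
Since $\bar k \le 3$, the first assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.three}]
Put $\alpha = (3n - 29)/78$. By Proposition \ref{pr.three} and
homogeneity, on $\{\rho > 0\}$ we have $\cL_J \log \rho \ge 0$ and
\[
\cL_J \rho^{-\alpha} = \alpha \rho^{-\alpha}
\Bigl( \frac\alpha2 \sum_i (\sV_i \log \rho)^2 - \cL_J \log \rho \Bigr)
\le 0
\]
for all $J \in O(n)$. By Item {\bf (b)} both signs persist for every
control. Fix $t_0 \ge 0$ and work on the event
$\{\rho(D_{t_0}) > 0\}$. By Item {\bf (c)}, $\rho(D_t) > 0$ for all
$t \ge t_0$. Hence $\rho(D_t)^{-\alpha}$ is a positive local
supermartingale. If $({\mathcal F}_t)$ denotes the filtration, the
maximal inequality gives
\begin{equation}\label{ineq.max}
{\mathbb P} \Bigl( \inf_{t \ge t_0} \rho(D_t) \le s\, \rho(D_{t_0})
 \Bigm| {\mathcal F}_{t_0} \Bigr) \le s^{\alpha}
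\qquad (0 < s < 1).
\end{equation}
Together with \eqref{ineq.hom} and $\rho \ge |a|$, this shows that,
almost surely, $\inf_{t \ge t_0} d(X_t, Y_t) > 0$ for every rational
$t_0$ with $a_{t_0} \ne 0$.

Take $\zeta$ from Lemma \ref{lm.sep}. If $\zeta = \infty$, that lemma
gives the conclusion. If $\zeta < \infty$, then by continuity there is a
rational $t_0 > \zeta$ such that $a_{t_0} \ne 0$ and $d(X_t, Y_t)$ is
bounded away from zero on $[0, t_0]$. The conclusion follows in this
case too.
\end{proof}

\begin{remark}
The proof shows where step two differs. The term $\sum_i [q_i, h_i]$ in
\eqref{eq.wi} is a drift of the areas, and it is linear in the
antisymmetric part of $J$. The coupling in \cite{ke} uses this drift.
Above it is outweighed by $\sum_i |[b, h_i]|^2$, the noise that a
difference of areas creates on the third layer.
\end{remark}

\section{On sub-Riemannian manifolds}

Let $M$ be as in Theorem \ref{tm.mfd}, and fix a local frame
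$V_1, \ldots, V_n$ satisfying \eqref{cond.M}. As in
\cite[Section 4]{it}, choose a set $\cH$ of words such that the iterated
brackets $\be_{[I]}$, $I \in \cH$, form a basis of $\fm$. For
$u = \sum_{I \in \cH} u^I \be_{[I]}$ put
$V_u = \sum_{I \in \cH} u^I V_{[I]}$.

By \eqref{cond.M} the fields $V_{[I]}$, $I \in \cH$, span $\cD_3 = TM$.
Their number is $\dim M$, so they form a frame. In particular $M$ is
equiregular. For $u \in \fm_j$ and $u' \in \fm_k$,
\begin{equation}\label{eq.symb}
[V_u, V_{u'}] - V_{[u, u']} \ \mbox{ is a section of } \cD_{j+k-1} .
\end{equation}
This follows from \eqref{cond.M} if $j + k = 3$ and is trivial otherwise.

For nearby points $x, y$ define $u = \Theta(x,y) \in \fm$ by
$y = \exp(V_u) x$, where $\exp$ denotes the time-one flow. Then $(x, u)$
are coordinates near the diagonal, the diagonal is $\{u = 0\}$, and
$\Theta(y,x) = -\Theta(x,y)$. We work on $O \times O$, where $O$ is a
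small open set. We take $O$ so small that all these objects are smooth
near the closure of $O \times O$ and $\rho(u) \le 1$ there.

Give $u^I$ the weight $|I|$. A function has {\it order $k$} if it is a
finite sum of smooth functions times monomials in $u$ of weight at least
$k$. Such a function is $O(\rho^k)$. Its derivative in $u^I$ has order
$k - |I|$, and its derivatives in $x$ have order $k$. We call a smooth
vector field in $(x,u)$ a {\it remainder} if its $u^I$-component has
order $|I|$ for every $I \in \cH$.

Let $V_i^x$ and $V_i^y$ denote $V_i$ acting on the first and on the
second point. The next lemma is a form of the approximation theorems of
Rothschild--Stein \cite{rs} and M\'etivier \cite{me}. We include the
proof for the present case.

\begin{lemma}\label{lm.approx}
With the fields \eqref{eq.LR}, both $V_i^x - \sL_i$ and $V_i^y - \sR_i$
are remainders.
\end{lemma}

\begin{proof}
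The derivative of $u \mapsto \exp(V_u)x$ in the direction $u'$ is
\[
\int_0^1 \bigl( \exp(sV_u)_* V_{u'} \bigr)(y)\, ds
= \Bigl( V_{u'} - \frac12 [V_u, V_{u'}]
 + \frac16 [V_u, [V_u, V_{u'}]] \Bigr)(y) + O(|u|^3).
\]
Write it as $V_{Bu'}(y)$, where $B = B(x,u)$ is an endomorphism of $\fm$.
Say that an endomorphism has type $s$ if its block from $\fm_j$ to
$\fm_l$ has order $l - j + s$ for all $j, l$. Types add under
composition, and every smooth endomorphism has type $-2$.

The map $B_0 = 1 - \frac12 {\rm ad}_u + \frac16 {\rm ad}_u^2$ and its
inverse $1 + \frac12 {\rm ad}_u + \frac1{12} {\rm ad}_u^2$ have type
$0$. By \eqref{eq.symb}, and because the Taylor remainder has order $3$,
the map $B - B_0$ has type $1$. So $B = B_0(1 - K)$ with $K$ of type $1$,
and
\[
B^{-1} - B_0^{-1} = (K + K^2) B_0^{-1} + K^3 B^{-1}
\]
has type $1$. Since $V_i^y \Theta = B^{-1} \be_i$ and
$\sR_i = B_0^{-1} \be_i$, the claim for $V_i^y$ follows. The claim for
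$V_i^x$ then follows from $\Theta(x,y) = -\Theta(y,x)$ and
$\sL_i(u) = -\sR_i(-u)$.
\end{proof}

In the frame, $\Delta/2 = \frac12 \sum_i V_i^2 + V_0$, where
$V_0 = \sum_i \beta_i V_i$ and $\beta_i = \frac12 {\rm div}_\mu V_i$.
The fields $V_i$ are pointwise independent. Hence, while a co-adapted
pair $(X,Y)$ stays in $O \times O$, it solves an equation as in Item
{\bf (b)}, with the fields $V_i^x$, $V_i^y$ and
${\mathsf B} = V_0^x + V_0^y$. Let $\cL_J^M$ be the corresponding
operator, and put $\sigma = \log \rho(u)$.

\begin{proposition}\label{pr.mfd}
There is a constant $C$ such that $\cL_J^M \sigma \ge -C$ on
$O \times O$ off the diagonal, for all $J \in O(n)$.
\end{proposition}

\begin{proof}
Put $\kappa^2 = \theta + |a|^2/\rho^2 + |b|^2/\rho^4$. All bounds below
are uniform in $J$ and in the point. By Proposition \ref{pr.three} and
homogeneity,
\[
\frac12 \sum_i \sV_i^2 \sigma \ge \frac{\kappa^2}{48 \rho^2} .
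\]
By Lemma \ref{lm.approx},
$V_i^x + \sum_j J_{ji} V_j^y = \sV_i + \sT_i$ with a remainder $\sT_i$.
Homogeneity gives $\partial_I \sigma = O(\rho^{-|I|})$ and
$\partial_I \partial_{I'} \sigma = O(\rho^{-|I| - |I'|})$. By
\eqref{eq.vi}, the components of $\sV_i$ satisfy
$\sV_i^I = O(\kappa \rho^{|I| - 1})$. It follows that
\[
\sT_i^2 \sigma = O(1), \qquad
\sV_i \sT_i \sigma = O(\kappa/\rho), \qquad
\sT_i \sV_i \sigma
 = \sum_I (\sT_i \sV_i^I)\, \partial_I \sigma + O(\kappa/\rho).
\]
The function $\sT_i \sV_i^I$ vanishes if $|I| = 1$, and has order
$|I| - 1 \in \{1, 2\}$ otherwise. Monomials of weight $1$ or $2$ involve
only $a$ and $b$. Hence
$\sT_i \sV_i^I = O(\kappa \rho^{|I|-1} + \rho^{|I|})$, and
$\sT_i \sV_i \sigma = O(\kappa/\rho + 1)$.

For the drift, write
\[
V_0^x + V_0^y = \sum_i \beta_i(x) (V_i^x + V_i^y)
 + \sum_i (\beta_i(y) - \beta_i(x)) V_i^y .
\]
The field $V_i^x + V_i^y$ equals $[a + b, \be_i]$ plus a remainder, so
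the first sum applied to $\sigma$ is $O(\kappa/\rho + 1)$. The second is
$O(1)$, because $\beta_i(y) - \beta_i(x) = O(\rho)$ and
$V_i^y \sigma = O(1/\rho)$. By \eqref{eq.sq}, for some constant $C_1$,
\[
\cL_J^M \sigma \ge \frac{\kappa^2}{48\rho^2} - C_1 \frac\kappa\rho - C_1
\ge -12 C_1^2 - C_1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm.mfd}]
Cover $M$ by finitely many sets $O$ as above. Fix one of them and a
rational $t_0 \ge 0$. On the event that $X_{t_0}$ and $Y_{t_0}$ are
different points of $O$, run the pair until it leaves $O \times O$.
By Proposition \ref{pr.mfd} and Items {\bf (b)} and {\bf (c)}, the
stopped pair almost surely does not reach the diagonal in finite time.

Suppose that $X$ and $Y$ meet for the first time at $\tau < \infty$.
Then $\tau > 0$. By continuity the pair stays in some $O \times O$ during
$[t_0, \tau]$ for a rational $t_0 < \tau$. Hence the event of a meeting
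is contained in a countable union of null sets.
\end{proof}

\section{Examples}

\begin{example}\label{ex.ito}
(An explicit finite set of integrals)~
Let $W$ be a ten-dimensional Brownian motion, and consider
\[
W^i_t, \qquad \int_0^t W^i_s\, dW^j_s, \qquad
\int_0^t \!\! \int_0^s W^i_r\, dW^j_r\, dW^k_s
\qquad (i, j, k \mbox{ distinct}).
\]
For these integrals the It\^o and Stratonovich conventions agree. They
are the coordinates of $S(W)$ in the quotient of $T^3(\R^{10})$ by the
ideal spanned by the words with a repeated letter. The image of
$\fg^3(\R^{10})$ in this quotient is $\fm$. So two copies of this
system coincide exactly when $\rho(D_t) = 0$. By \eqref{ineq.max}, two
co-adapted copies which start at different points of $\exp \fm$ almost
surely never coincide. Thus the conjecture fails under either convention.
\end{example}

\begin{example}\label{ex.max}
(Couplings that look ahead)~
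The law of $S(W)_1$ has a density $p$ with respect to Haar measure on
$G^N(\R^n)$, because its logarithm is non-degenerate in the sense of
Malliavin \cite[Section 3]{it}. By scaling, the total variation distance
between the laws of $X_t$ and $Y_t$ is
\[
\tfrac12 \| p(g_t^{-1}\, \cdot\,) - p \|_{L^1},
\qquad g_t = \delta_{1/\sqrt t}(x^{-1} y).
\]
It tends to $0$ as $t \to \infty$, since $g_t \to \one$. A maximal
coupling \cite{ss} is therefore successful for all $x$ and $y$.
The failure in Theorems \ref{tm.main} and \ref{tm.three} is caused by
the adaptedness requirement alone.
\end{example}

\begin{example}\label{ex.mfd}
(Compact manifolds)~
The algebra $\fm$ has rational structure constants. By Malcev's theorem
the group $\exp \fm$ has a cocompact lattice $\Gamma$. Let
$M = \Gamma \backslash \exp \fm$, and let $Z_i$ be the vector field on
$M$ induced by the left-invariant field $\be_i$. Choose any smooth
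positive functions $f_1, \ldots, f_n$ on $M$, and declare the fields
$V_i = f_i Z_i$ orthonormal. Modulo $\cD_2$,
\[
[[V_i, V_j], V_j] = f_i f_j^2\, [[Z_i, Z_j], Z_j] = 0 .
\]
For $n \ge 10$, Theorem \ref{tm.mfd} applies to each of these metrics
and to every smooth positive measure.
\end{example}

\end{document}
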